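\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\D{\mathbb D}
\renewcommand\H{\mathbb H}
\renewcommand\P{\mathbb P}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\Res{\operatorname{Res}}
\newcommand\dist{\operatorname{dist}}
\newcommand\HS{\mathrm{HS}}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\m{\mathbf m}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
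\newcommand\cV{\mathcal V}

\title[Universality of the smallest gaps]{Universality of the smallest gaps between eigenvalues of real i.i.d.\ matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the limiting law of the smallest gaps in the entire spectrum, real axis included, of a matrix with i.i.d.\ real subgaussian entries. The limit does not depend on the entry distribution, which may be discrete. If the entries take only two values, an arbitrarily small neighborhood of the origin is excluded.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
The two closest eigenvalues of a large random matrix are much nearer to each other than typical neighbors, and their distance measures the strength of eigenvalue repulsion. For the classical unitary and Hermitian ensembles, its limiting law was found by Vinson \cite{V}, Ben Arous and Bourgade \cite{BAB}, and Feng, Tian, and Wei \cite{FTW}; see also \cite{So}. General entry distributions are harder, because these gaps lie far below the scale of the usual universality theorems. Bourgade \cite{Bo} treated Wigner matrices with smooth entries, and Zhang \cite{Zh} treated complex Hermitian Wigner matrices whose entries take sufficiently many values.

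For planar spectra, Shi and Jiang \cite{SJ} proved a Poisson limit at scale $n^{-3/4}$ for the complex Ginibre ensemble, which Charlier \cite{Ch} extended to random normal matrices. The work closest to ours is that of Lopatto and Meeker \cite{LM}. They obtained the same limit for the real Ginibre ensemble in domains compactly contained in the upper half disk, and left open the case of regions meeting the real line. Largest gaps are studied in \cite{LO,Mo}. All of these planar results rest on determinantal or Pfaffian formulas.

For matrices with general i.i.d.\ entries, there are polynomial lower bounds on the smallest gap \cite{Ge,LuO,BGKS}, and the bulk correlation functions are universal at the typical spacing $n^{-1/2}$ \cite{TV15,MO,Os,DY}. To our knowledge, neither the law nor the exact order of the smallest gap was known beyond the Gaussian case.

In this work, we remove both the Gaussian assumption and the restriction on the domain from the theorem of \cite{LM}. The real axis contributes new terms, also in the Gaussian case. It carries only about $\sqrt n$ eigenvalues, but their repulsion is weaker, and it produces gaps of the same order $n^{-3/4}$ as the rest of the spectrum.

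\subsection{Main Result}
We write $\H$ for the open upper half-plane and $\D^+=\{z\in\H:|z|<1\}$.

\begin{definition}
A real random variable $\xi$ is \emph{standard} if $\E\xi=0$, $\E\xi^2=1$, and $\E e^{c\xi^2}<\infty$ for some $c>0$. Let $G$ be an $n\times n$ matrix of independent copies of $\xi$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $W=n^{-1/2}G$. The \emph{gap process} is the point process on $\C^2$ given by
\[
\chi^{(n)}=\sum_{i<j}\delta_{\left((\lambda_i+\lambda_j)/2,\ n^{3/2}(\lambda_i-\lambda_j)^2\right)}.
\]
\end{definition}

The second coordinate is positive for two distinct real eigenvalues and negative for a conjugate pair.

\begin{definition}
Let $\chi_\R$ and $\chi_+$ be independent Poisson processes with intensities
\[
\frac{dx\,du}{4\sqrt{2\pi}}\ \text{ on }[-1,1]\times\R,
\qquad
\frac{d^2z\,d^2u}{4\pi^2}\ \text{ on }\D^+\times\C.
\]
Set $\chi=\chi_\R+\chi_++\overline{\chi_+}$, where the bar denotes conjugation of both coordinates.
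\end{definition}

\begin{theorem}\label{t:main}
Let $\xi$ be standard. If the support of $\xi$ has at least three points, then $\chi^{(n)}$ converges in distribution to $\chi$ in the vague topology on $\C^2$. If it has two points, the same convergence holds on $(\C\setminus\{0\})\times\C$.
\end{theorem}

\begin{corollary}\label{c:main}
Let $\xi$ be standard.
\begin{enumerate}
\item If the support of $\xi$ has at least three points, then for all $r>0$,
\[
\lim_{n\to\infty}\P\Big(n^{3/4}\min_{i\ne j}|\lambda_i-\lambda_j|>r\Big)=\exp\Big(-\frac{r^2}{\sqrt{2\pi}}-\frac{r^4}{8}\Big).
\]
\item Let $\Omega$ be a domain with $\overline\Omega\subset\D^+$ and $|\partial\Omega|=0$. The numbers $n^{3/4}|\lambda_i-\lambda_j|$, for $i<j$ and $\lambda_i,\lambda_j\in\Omega$, converge to a Poisson process of intensity $\pi^{-1}|\Omega|\,r^3\,dr$.
\end{enumerate}
\end{corollary}

\begin{remark}
Part (2) is the Poisson limit of \cite{LM}, now for every standard law, including random signs. We expect part (1) to hold for two-point laws as well, but we do not prove this: for such laws we cannot exclude additional gaps at distance $o(1)$ from the origin.
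\end{remark}

\subsection{Proof Ideas}
Suppose first that the logarithm of the entry density has second derivative bounded below. In the real Schur decomposition \cite{Ed}, one pair of eigenvalues can be moved while all others stay fixed, and its conditional density is log-subharmonic up to harmless factors. This gives bounds on the correlation functions with no loss in $n$. It also shows that they are equicontinuous once the repulsion factors are divided out. The smallest gaps are therefore governed by the number of pairs at distance $sn^{-1/2}$, for small fixed $s$, and bulk universality \cite{Os} gives a law of large numbers for this count. The averaging argument is modeled on Thoma's for Coulomb gases \cite{Th}, and the Schur decomposition was brought to universality questions in \cite{MO}.

General laws are reached by replacing one row at a time, in the spirit of \cite{TV15}. The presence of eigenvalues at $k$ prescribed points depends on a given row only through $4k$ linear forms and the diagonal entry. We show that these forms are delocalized and, by the method of Rudelson and Vershynin \cite{RV08}, far from the integer lattice. A local Edgeworth expansion then compares the probabilities of these rare events with a small \emph{relative} error. Arithmetic local limit theorems play a similar part in the work of Cook and Nguyen \cite{CN} and Michelen and Yakir \cite{MY} on random polynomials. A two-point law cannot be matched to four moments by a law with a density, so we also need an error bound with no logarithmic loss. We prove such a bound only away from the origin.

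\subsection{Outline}
Section~\ref{s:prelim} collects notation and known results. Section~\ref{s:main} deduces the theorem from three key lemmas, which are proved in Section~\ref{s:lemmas}. The auxiliary lemmas are proved in Section~\ref{s:aux}.

\section{Preliminary Results}\label{s:prelim}
The constants $C,c>0$ may change from line to line, and $D(z,r)$ denotes an open disk. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-A})$ for every $A$. We write $m_j(\xi)=\E\xi^j$.

\subsection{Regular Laws}
\begin{definition}
A random vector or matrix is \emph{$K$-regular} if it has a positive density $p$ such that $\log p(x)+K|x|^2/2$ is convex, where $|x|$ is the Euclidean norm of the entries. Let $\cC_K$ be the class of $K$-regular real $n\times n$ matrices $G$.
\end{definition}

A matrix with independent $K$-regular entries lies in $\cC_K$. Adding an independent $N(0,t)$ variable to any random variable makes it $t^{-1}$-regular, because Laplace transforms are log-convex.

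\begin{lemma}\label{l:match}
Let $\xi$ be standard. For $0<t\le1/2$ there are regular standard variables $\xi_t$, subgaussian uniformly in $t$, with $m_3(\xi_t)=m_3(\xi)$ and $|m_4(\xi_t)-m_4(\xi)|\le Ct$. If the support of $\xi$ has at least three points, some regular standard $\xi_*$ has the same first four moments as $\xi$.
\end{lemma}
\begin{proof}
Since $\E(\xi^2-m_3\xi-1)^2\ge0$, we have $m_4-m_3^2\ge1$, with equality only for two-point laws. For $a,b>0$ with $ab\ge1$, the standard law $\eta$ on $\{-a,0,b\}$ has $m_3=b-a$ and $m_4-m_3^2=ab$. Consider $\sqrt{1-t}\,\eta+N(0,t)$ with $b-a=(1-t)^{-3/2}m_3(\xi)$. Taking $ab=m_4(\xi)-m_3(\xi)^2$ gives $\xi_t$. If this number exceeds $1$ and $t$ is small, a change of $O(t)$ in $ab$ matches the fourth moment exactly.
\end{proof}

\subsection{Bulk Universality and Standard Estimates}
\begin{theorem}[{Osman \cite[Theorem 2.2]{Os}}]\label{t:osman}
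Let $\xi$ be standard and fix $z\in\D^+\cup(-1,1)$. Let $F$ be smooth and compactly supported in $\C^k$, and in $\H^k$ if $z$ is real. Then
\[
\lim_{n\to\infty}\E\sum_{i_1,\dots,i_k\text{ distinct}}F\big(\sqrt n(\lambda_{i_1}-z),\dots,\sqrt n(\lambda_{i_k}-z)\big)=\int F\rho_k,
\]
where $\rho_k$ is the corresponding limit for the real Ginibre ensemble.
\end{theorem}

The limits were computed in \cite{BS}. For $z\in\D^+$ they are determinantal with kernel $\pi^{-1}\exp(u\bar v-|u|^2/2-|v|^2/2)$. For real $z$,
\begin{equation}\label{e:rho1}
\rho_1(x+iy)=\sqrt{2/\pi}\;y\,e^{2y^2}\operatorname{erfc}(\sqrt2\,y),
\end{equation}
and $\rho_2(u,v)-\rho_1(u)\rho_1(v)$ has Gaussian decay in $\Re(u-v)$, uniformly for bounded imaginary parts.

We also use the following facts.
\begin{itemize}
\item For independent, centered, uniformly subgaussian entries, $\|W\|\le C$ w.o.p. For standard i.i.d.\ entries, $\max_i|\lambda_i|\le1+o(1)$ in probability \cite{BY}.
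\item (Hanson--Wright \cite{RV13}.) If $x$ has independent, centered, uniformly subgaussian coordinates, then $\P(|x^*Mx-\E x^*Mx|>s)\le2\exp(-c\min(s^2/\|M\|_\HS^2,s/\|M\|))$.
\item (Negative second moment identity \cite{TV10}.) If a matrix has independent columns and singular values $s_j$, then $\sum s_j^{-2}=\sum d_j^{-2}$, where $d_j$ is the distance from column $j$ to the span of the others.
\item (Carbery--Wright \cite{CW}.) If $f$ is a quadratic polynomial in a Gaussian vector and $\E f^2=1$, then $\P(|f|\le s)\le C\sqrt s$.
\end{itemize}

\subsection{Correlation Functions of Quadratic Factors}\label{s:schur}
Let $G\in\cC_K$ have density $p$. Here and in Sections~\ref{s:apriori} and \ref{s:regular}, ``eigenvalue'' refers to $G$, so the typical spacing has order one.

Identify $q(\zeta)=(\zeta-x)^2-\Delta$ with $(x,\Delta)\in\R^2$, and set $dq=dx\,d\Delta$. Put $y(q)=\sqrt{\max(-\Delta,0)}$ and $z(q)=x+iy(q)$. Let $q_z$ be the quadratic with roots $z,\bar z$, so that $dq_z=2\Im z\,d^2z$ on $\H$.

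Pairwise coprime real quadratic factors $q_1,\dots,q_k$ of $\det(\zeta-G)$ determine a flag of invariant subspaces. In an adapted orthonormal basis, $G$ is block triangular, with $2\times2$ diagonal blocks $B_1,\dots,B_k$ and one remaining block. Up to a constant, the Jacobian of this decomposition is the product of the absolute resultants of the characteristic polynomials of all pairs of diagonal blocks; see \cite{Ed} and \cite[Section 4]{Os}. Indeed, rotating two blocks $B,B'$ into each other has derivative $Z\mapsto ZB-B'Z$. Write each $2\times 2$ block as
\[
\begin{pmatrix}x+r\cos\theta&r\sin\theta\pm\sigma\\ r\sin\theta\mp\sigma&x-r\cos\theta\end{pmatrix},\qquad r,\sigma\ge0.
\]
Then $\Delta=r^2-\sigma^2$, and Lebesgue measure is proportional to $dq\,d\sigma\,d\theta$. Integrating out everything except the $q_a$ defines $\varrho_k(q_1,\dots,q_k)$, the density of the expected number of such $k$-tuples.

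Now fix every variable except the block $B_a$. Let $\bar p(x,r,\sigma)$ be $p$ integrated over $\theta$ and summed over the sign, and let $P$ be the product of the characteristic polynomials of the other diagonal blocks. As a function of $q_a$, $\varrho_k$ is a mixture of the functions
\begin{equation}\label{e:H}
H(q)=|\Res(q,P)|\,w(q),\qquad w(x,\Delta)=\int_{\sigma\ge y(q)}\bar p\big(x,\sqrt{\sigma^2+\Delta},\sigma\big)\,d\sigma.
\end{equation}
The mixing measure does not depend on $q_a$, and $P$ is divisible by the other $q_b$. In the same way, $\E\sum_qF(q,\det(\zeta-G)/q)$ is a mixture of the integrals $\int F(q,P)H(q)\,dq$, for any $F\ge0$.

\section{Proof of Main Result}\label{s:main}
We state three lemmas, whose proofs appear in Section~\ref{s:lemmas}.

\begin{lemma}\label{l:apriori}
Fix $K,R\ge1$. The following hold uniformly over $G\in\cC_K$, for the eigenvalues of $G$ in $D(0,R\sqrt n)$.
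\begin{enumerate}
\item For $s\le1/10$, two of them lie within distance $s$ with probability at most $C(\sqrt n s^2+ns^4)$.
\item For $s=Rn^{-1/4}$, the number of pairs within distance $s$ has bounded moments of every order. The probability that three of them lie in a disk of radius $s$ tends to zero.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:regular}
If $\xi$ is standard and regular, then $\chi^{(n)}$ converges in distribution to $\chi$ on $\C^2$.
\end{lemma}

For $F$ on $\C^k$, let $N(F)=\sum F(\lambda_{i_1},\dots,\lambda_{i_k})$, summed over distinct indices. We consider two settings.
\begin{enumerate}
\item[(A)] $\cA=\{\eps<|z|<1/\eps\}$ for some $\eps>0$, $k$ is arbitrary, and $\xi'=\xi_t$.
\item[(O)] The support of $\xi$ has at least three points, $\cA=D(0,\eps_0)$ for a sufficiently small $\eps_0(\xi)>0$, $k\le2$, and $\xi'=\xi_*$.
\end{enumerate}

\begin{lemma}\label{l:compare}
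In either setting there are $K$ and $C$, independent of $t$, with the following property. Let $F_n\colon\C^k\to[0,1]$ be $n$-Lipschitz and supported in a fixed compact subset of $\cA^k$. If $M=\limsup_n\sup_{G\in\cC_K}\E N(F_n)$ is finite, then
\[
\limsup_{n\to\infty}|\E_\xi N(F_n)-\E_{\xi'}N(F_n)|\le CM\,|m_4(\xi)-m_4(\xi')|.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\phi\ge0$ be smooth and compactly supported in $(\C\setminus\{0\})\times\C$. Grouping equal indices, we write $\chi^{(n)}(\phi)^m=\sum_{k\le2m}N(F_{k,n})$. Each $F_{k,n}$ is a constant multiple of a function allowed in setting (A), and $M<\infty$ by Lemma~\ref{l:apriori}(2). Hence
\[
\limsup_{n\to\infty}|\E_\xi\chi^{(n)}(\phi)^m-\E_{\xi_t}\chi^{(n)}(\phi)^m|\le Ct.
\]
By Lemmas~\ref{l:apriori}(2) and \ref{l:regular}, the second expectation tends to $\E\chi(\phi)^m$. Let $t\to0$. The moments of $\chi(\phi)$ determine its law, so $\chi^{(n)}(\phi)$ converges in distribution to $\chi(\phi)$. This gives the convergence on $(\C\setminus\{0\})\times\C$ \cite[Theorem 4.11]{Ka}.

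Suppose the support of $\xi$ has at least three points. Let $0\le\phi\le1$ be smooth and supported in $D(0,\eps)\times D(0,R)$, with $\eps<\eps_0$. Setting (O) gives
\[
\lim_n\E_\xi\chi^{(n)}(\phi)=\lim_n\E_{\xi_*}\chi^{(n)}(\phi)=\E\chi(\phi)\le C_R\,\eps.
\]
Letting $\eps\to0$ extends the convergence to $\C^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Since $\|W\|\le C$ w.o.p., the probability in (1) tends to the probability that $\chi$ has no point with $|u|\le r^2$. The intensities of $\chi_\R$ and $\chi_+$ give this set masses $r^2/\sqrt{2\pi}$ and $r^4/8$. For (2), the set $\Omega\times\{|u|\le r^2\}$ has mass $|\Omega|r^4/(4\pi)$, and its boundary is null.
\end{proof}

\section{Proofs of Main Lemmas}\label{s:lemmas}
\subsection{Proof of Lemma~\ref{l:apriori}}\label{s:apriori}
The next lemma, proved in Section~\ref{s:aux}, describes the weight in \eqref{e:H}. Its constants depend only on $K$.

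\begin{lemma}\label{l:weight}
There is $\hat w\colon\C\to(0,\infty]$, invariant under conjugation, such that $\hat w(z)e^{(K+1)|z|^2}$ is log-convex and
\[
\hat w(z)\le w(q_z)\le\min\big(C,1+|\Im z|^{-2}\big)\,\hat w(z).
\]
Moreover, $w(x,\Delta)=(1+O(|\Delta|^{1/2}))\,w(x,0)$ for $|\Delta|\le1$.
\end{lemma}

Let $\mathsf M(q)$ be the integral of $H$ over the quadratics having a root in $\H\cap D(z(q),8)$.

\begin{lemma}\label{l:move}
The following bounds hold whenever the relevant $\mathsf M$ is finite.
\begin{enumerate}
\item If $\Delta\le1$, then
\[
H(q)\le\frac{C\,\mathsf M(q)}{1+y(q)}\prod_{q(\alpha)=0}\ \prod_{P(\mu)=0}\min\Big(1,\frac{|\alpha-\mu|}4\Big).
\]
\item If $|\Delta|\le1$, then $|H(x,\Delta)-H(x,0)|\le C|\Delta|^{1/2}\,\mathsf M(x,0)$.
\item Suppose $P(z_0)=0$ and $\Im z_0\ge10$. For $s\le1$, the function $\Im z\cdot H(q_z)/|z-z_0|^2$ oscillates on $D(z_0,s)$ by at most $C(s+1/\Im z_0)\,\mathsf M(q_{z_0})$.
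\end{enumerate}
\end{lemma}
\begin{proof}
Put $u=|P|^2\hat w$ and $K'=K+1$. Since $\mathsf M(q)<\infty$, convexity shows that $\hat w$ is finite on $D(z(q),8)$. Let $z_1\in D(z(q),3)$ and $4\le r\le5$. By Jensen's formula and convexity, the mean of $\log u$ on the circle $|z-z_1|=r$ is at least
\[
\log u(z_1)-25K'+2\sum_{P(\mu)=0}\log^+\frac4{|z_1-\mu|}.
\]
The mean of $\log|\Im z|$ over the annulus formed by these circles is at least $\log(1+y(q))-C$. Jensen's inequality for $u(z)|\Im z|$ on this annulus gives
\begin{equation}\label{e:submean}
u(z_1)\le\frac{C\,\mathsf M(q)}{1+y(q)}\prod_{P(\mu)=0}\min\Big(1,\frac{|z_1-\mu|}4\Big)^2.
\end{equation}
This proves (1) for $\Delta\le0$, since $P$ is real. If $q$ has real roots $x_1,x_2$, then $w(q)\le C\hat w(x)\le C\sqrt{\hat w(x_1)\hat w(x_2)}$. Thus $H(q)\le C\sqrt{u(x_1)u(x_2)}$, and (1) follows again.

Let $z_0=x$ in case (2). On $D(z_0,3)$, the log-convex function $\hat w(z)e^{K'|z-z_0|^2}$ is the maximum of a family of functions $|e^{\ell(z)}|^2$ with $\ell$ complex affine. By \eqref{e:submean}, each entire function $f=Pe^\ell$ satisfies $|f|^2\le C\mathsf M/(1+\Im z_0)$ on this disk.

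For (2), choose $\ell$ attaining the maximum at $x$. Then
\[
|f(x+\sqrt\Delta)f(x-\sqrt\Delta)|=|\Res(q,P)|\,\hat w(x).
\]
By Cauchy's estimates, this differs from its value at $\Delta=0$ by at most $C\mathsf M|\Delta|^{1/2}$. Lemma~\ref{l:weight} now gives (2).

For (3), the maximum principle and Cauchy's estimates show that all the functions $|f(z)/(z-z_0)|^2$ are bounded by $C\mathsf M/\Im z_0$ on $D(z_0,1)$, with the same bound on their Lipschitz constants. The same is then true of their maximum, and hence of $u(z)/|z-z_0|^2$. Replacing $\hat w(z)$ by $w(q_z)$, and $\Im z_0$ by $\Im z$, costs a relative error $O(1/\Im z_0)$.
\end{proof}

\begin{lemma}\label{l:corr}
Let $\mathcal N(z)$ be the number of eigenvalues in $\H\cap D(z,1)$. Uniformly over $G\in\cC_K$ and $z$, we have $\E\,4^{\mathcal N(z)}\le C$. If all $\Delta_a\le1$, then
\begin{equation}\label{e:corr}
\varrho_k(q_1,\dots,q_k)\le C_k\prod_a\frac1{1+y(q_a)}\prod_{a<b}\ \prod_{q_a(\alpha)=q_b(\beta)=0}\min(1,|\alpha-\beta|).
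\end{equation}
\end{lemma}
\begin{proof}
Let $\nu=\sup_z\E\mathcal N(z)\le n$. Apply Lemma~\ref{l:move}(1) to a factor with a root in $\H\cap D(z,1)$. Each of the other $\mathcal N(z)-1$ eigenvalues there contributes, together with its conjugate, a factor at most $1/4$. Integrating over $q$ and over the mixture gives
\[
\E\big[\mathcal N(z)4^{\mathcal N(z)-1}\big]\le C\,\E\#\{\text{eigenvalues in }\H\cap D(z,9)\}\le C\nu.
\]
By Jensen's inequality, $\nu4^{\nu-1}\le C\nu$. Hence $\nu\le C$, and the first claim follows.

For \eqref{e:corr}, apply Lemma~\ref{l:move}(1) to $q_1,\dots,q_k$ in turn. At each step keep the repulsion factors with the quadratics not yet moved. What remains is the expected number of $k$-tuples of eigenvalues in $\H$ lying in given disks of radius $8$, which is bounded.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:apriori}]
An \emph{elementary gap} is a factor with $|\Delta|\le s^2$, or a pair of eigenvalues in $\H$ within distance $s$. If two eigenvalues lie within distance $s$, then one of them or its conjugate belongs to an elementary gap. By \eqref{e:corr}, the expected number of $m$-tuples of elementary gaps in $D(0,2R\sqrt n)$ with no eigenvalue in common is at most $C_m(\sqrt ns^2+ns^4)^m$. Taking $m=1$ proves (1).

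Let $s=Rn^{-1/4}$. By \eqref{e:corr}, three eigenvalues lie in a disk of radius $s$ that avoids $\R$ with probability $O(ns^{10})$. If the disk meets $\R$, there is a factor with $|\Delta|\le4s^2$ and a further eigenvalue within $Cs$ of both its roots. By Lemmas~\ref{l:move}(1) and \ref{l:corr}, this has probability $O(\sqrt ns^4)$. Both bounds tend to zero.

The same two lemmas show that $l+2$ eigenvalues lie in some disk of radius $s$ with probability at most $Cn(Cs)^l$. So the largest number $\mathcal M$ of eigenvalues in such a disk has bounded moments. The size $S$ of a maximal family of disjoint elementary gaps has bounded moments by the first paragraph. The number of pairs within distance $s$ is at most $C\mathcal M^2S$, which proves (2).
\end{proof}

\subsection{Proof of Lemma~\ref{l:regular}}\label{s:regular}
Let $\phi_0\in C_c(\R^2)$ and $\phi_1\in C_c(\C^2)$ be nonnegative. For small $s>0$, define
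\[
Z_s=\frac1{\sqrt n\,s^2}\sum_q\phi_0\Big(\frac x{\sqrt n},\frac{4\Delta}{s^2}\Big)+\frac1{2ns^4}\sum_{\mu\ne\mu'}\phi_1\Big(\frac\mu{\sqrt n},\frac{(\mu'-\mu)^2}{s^2}\Big).
\]
The first sum is over real quadratic factors, and the second is over eigenvalues in $\H$. Let $Z_s^{[m]}$ be the part of the expansion of $Z_s^m$ in which no two of the $m$ gaps share an eigenvalue. Put
\[
f_0(X)=\int\phi_0(X,u)\,du,\qquad f_1(Y)=\int\phi_1(Y,v^2)|v|^2\,d^2v=\frac12\int\phi_1(Y,u)\,d^2u.
\]

\emph{Step 1: changing the scale.} Express $\E Z_s^{[m]}$ through the functions $\varrho_k$. For each gap of the first kind substitute $x=\sqrt nX$ and $4\Delta=s^2u$. For each gap of the second kind substitute $\mu=\sqrt nY$ and $\mu'=\mu+sv$. We obtain a sum of integrals of a function $\mathcal G$ against products of the measures
\[
\tfrac14\phi_0(X,u)\,dX\,du\qquad\text{and}\qquad\tfrac12\phi_1(Y,v^2)|v|^2\,d^2Y\,d^2v.
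\]
Here $\mathcal G$ is $\varrho_k$ multiplied by $4\Im\mu\Im\mu'/|\mu-\mu'|^2$ for each gap of the second kind. It is bounded, by \eqref{e:corr}. The region where some $\Im\mu\le n^{1/4}$ therefore contributes $o(1)$.

Outside this region, apply parts (2) and (3) of Lemma~\ref{l:move} to one gap at a time, and bound the mixtures of $\mathsf M$ by \eqref{e:corr}. This shows that $\mathcal G$ is within $C(s+n^{-1/4})$ of a function of the variables $X,Y$ alone, which does not depend on $s$. So if $\tilde Z_s$ is built from other test functions with the same $f_0$ and $f_1$, then for fixed $s$,
\begin{equation}\label{e:scale}
\limsup_{n\to\infty}\big|\E Z^{[m]}_{n^{-1/4}}-\E\tilde Z_s^{[m]}\big|\le Cs.
\end{equation}
We take $\tilde\phi_j=f_j\otimes\psi_j$, with $\psi_j\ge0$ smooth, compactly supported, and normalized accordingly, and with $\psi_0$ supported in $(-1,0)$. Then $\tilde Z_s$ involves only eigenvalues in $\H$.

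\emph{Step 2: a law of large numbers.} Fix $s$. By Lemma~\ref{l:corr}, $\tilde Z_s$ has bounded moments, and the maximum of $\mathcal N(z)$ over $|z|\le C\sqrt n$ is $O(\log n)$ in $L^2$. Each gap has weight $O(n^{-1/2})$, so $\E|\tilde Z_s^m-\tilde Z_s^{[m]}|\to0$.

Let $\theta_L\le CL^{-2}$ be a smooth probability density on $D(0,L)$, and set
\[
T(Y)=\frac1{2s^4}\sum_{\mu\ne\mu'}\theta_L(\mu-\sqrt nY)\,\psi_1\Big(\frac{(\mu'-\mu)^2}{s^2}\Big).
\]
The second sum in $\tilde Z_s$ equals $\int f_1T\,d^2Y+o(1)$ in $L^1$. The variables $T(Y)$ are bounded in $L^2$, uniformly in $Y$ and $n$. They tend to zero in probability for $Y\notin\overline{\D^+}$. For $Y\in\D^+$, Theorem~\ref{t:osman} with $k\le4$ and the Gaussian decay of the kernel give $\limsup_n\E(T(Y)-a_1)^2\le C_sL^{-2}$, where
\[
a_1=\frac1{2s^4}\int\psi_1\Big(\frac{v^2}{s^2}\Big)\frac{1-e^{-|v|^2}}{\pi^2}\,d^2v.
\]
By dominated convergence, followed by $L\to\infty$, the second sum tends to $a_1\int_{\D^+}f_1$ in $L^1$.

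For the first sum, average in the same way over real intervals of length $L$. Theorem~\ref{t:osman} at real points gives the variance bound $C_s/L$. So this sum tends to $a_0\int_{-1}^1f_0$, where
\[
a_0=\frac1{s^2}\int_0^\infty\psi_0\Big(-\frac{4y^2}{s^2}\Big)\rho_1(iy)\,dy.
\]
As $s\to0$, we have $a_1\to1/(2\pi^2)$ and, by \eqref{e:rho1}, $a_0\to1/(4\sqrt{2\pi})$. Hence \eqref{e:scale} yields
\begin{equation}\label{e:factorial}
\lim_{n\to\infty}\E Z^{[m]}_{n^{-1/4}}=\big(\E\chi_\R(\phi_0)+\E\chi_+(\phi_1)\big)^m.
\end{equation}

\emph{Step 3: conclusion.} By Lemma~\ref{l:apriori}(2), we may replace $\mu$ by the midpoint of the gap and allow distinct gaps to share an eigenvalue, without changing the limit. Then \eqref{e:factorial} is the convergence of the factorial moments of the two gap processes to those of $(\chi_\R,\chi_+)$. Applied with $1-e^{-\phi_j}$ in place of $\phi_j$, it gives convergence of the Laplace functionals, by Bonferroni's inequalities.

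Pairs in the lower half-plane are mirror images of pairs in $\H$. Any other close pair forms, with its mirror image, a cluster of at least three eigenvalues. Such clusters are absent with probability tending to one. \qed

\subsection{Proof of Lemma~\ref{l:compare}}
Set $\kappa=1/100$. Let $\xi^\circ=\xi_{1/2}$ in setting (A) and $\xi^\circ=\xi_*$ in setting (O), and choose $K\ge1$ such that $\xi^\circ$ is $K$-regular.

A \emph{mixed law} $\m$ is the law of a matrix $G$ with independent rows, each having i.i.d.\ entries distributed as $\xi$, $\xi'$, $\xi^\circ$, or $N(0,2)$. Rows of the last kind are called \emph{inflated}, and their number $l(\m)$ is at most $\log^2n+2$. We write $\m^i$ and $\m^{ij}$ for $\m$ with the indicated rows inflated. Constants $C$ do not depend on $t$, but rates of convergence may.

Define
\[
\psi(z)=\sum_i\frac1{z-\lambda_i}-\one_{(\mathrm A)}\sum_j\frac1{z-W_{jj}},\qquad E=\bigcap_{a=1}^k\{|\psi(z_a)|>1/h_a\},
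\]
for $\mathbf z\in\cA^k$ and $h_1,\dots,h_k>0$. The second sum, present only in setting (A), and its derivative are $O(n)$ on $\cA$ w.o.p. After discarding a null set of $\mathbf z$, almost surely no $z_a$ is an eigenvalue of a principal submatrix of $W$. All estimates below are uniform in $\m$, $\mathbf z$, and the $h_a$.

Let $Q(\zeta)=\prod_a(\zeta-z_a)^2(\zeta-\bar z_a)^2$ and $d=4k$. Let $\cR$ be the space of functions $g=r/Q$ with $r$ a real polynomial of degree less than $d$, normed by the coefficients of $r$. Expand $g=\sum_{l\ge0}g_l\zeta^{-l-1}$ at infinity, and define the shift $Sg=\zeta g-g_0$. Then $Q(S)=0$.

For a set $I$ of indices, let $W_I$ be $W$ with the rows and columns in $I$ deleted. Let $\mathbf c_a$, for $a\in I$, be column $a$ of $W$ restricted to $I^c$, and let $\mathbf C_I$ be the matrix with these columns. Put
\[
v_I(\mathbf g)=\sum_{a\in I}g^a(W_I)\,\mathbf c_a\quad(\mathbf g\in\cR^I),\qquad\cV_I=v_I(\cR^I).
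\]
The space $\cV_I$ does not depend on the rows in $I$. Let the columns of $V$ be an orthonormal basis of it, and let $V_j$ denote the rows of $V$. If $v_I$ is injective, let $B$ and $\Theta$ represent $S$ and $\mathbf g\mapsto(g_0^a)_{a\in I}$ in this basis. Then
\begin{equation}\label{e:VB}
W_IV=VB+\mathbf C_I\Theta,\qquad Q(B)=0.
\end{equation}
For a matrix $V$ with $N\le n$ rows and orthonormal columns, set
\[
\ell(V)=\inf\big\{|v|:v\in\operatorname{range}V,\ \dist(v,\Z^N)<\min(|v|/2,n^\kappa)\big\}.
\]
We call $V$ \emph{$A$-spread} if $\max_j|V_j|\le n^{-1/2+\kappa}$ and $\ell(V)\ge n^A$. The next two lemmas are proved in Section~\ref{s:aux}.

\begin{lemma}\label{l:space}
Fix $A$, and let $|I|\in\{1,2\}$. The following hold w.o.p.
\begin{enumerate}
\item The map $v_I$ is injective and $\|B\|+\|\Theta\|\le C$. In setting (A), $\|B^{-1}\|\le C$. In setting (O), $\|\Theta\|\le Cn^{-1/2+\kappa}$.
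\item The matrix $V$ is $A$-spread.
\item For $j\notin I$, deleting coordinate $j$ maps $\cV_I$ into $\cV_{I\cup\{j\}}$. In setting (A),
\[
\sqrt n\,|V_j|\le C\Big(|\Pi\hat G_j|+\sum_{a\in I}|G_{ja}|\Big),
\]
where $\hat G_j$ is row $j$ of $G$ restricted to $(I\cup\{j\})^c$ and $\Pi$ is the orthogonal projection onto $\cV_{I\cup\{j\}}$.
\end{enumerate}
\end{lemma}

Write $\gamma_\sigma$ for the law $N(0,\sigma\,\mathrm{Id})$ and also for its density.

\begin{lemma}\label{l:edge}
For each $A$ there is $A'$ with the following property. Let $V$ be deterministic and $A'$-spread, with at most $2d$ columns. Let $\boldsymbol\eta$ have i.i.d.\ coordinates of law $\eta\in\{\xi,\xi',\xi^\circ\}$. There is a polynomial $R_\eta$, of degree bounded in terms of $A$ and with coefficients $o(1)$, such that $p_\eta=(1+R_\eta)\gamma_1$ satisfies
\[
\P(V^T\boldsymbol\eta\in\cS)=\int_\cS p_\eta+O(n^{-A}),
\]
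uniformly over sets $\cS$ defined by at most $k+1$ strict quadratic inequalities. For two such laws, $R_\eta-R_{\eta'}$ is the sum of a quartic with coefficients at most $C|m_4(\eta)-m_4(\eta')|\sum_j|V_j|^4$ and a polynomial with coefficients $o(1/n)$.
\end{lemma}

\emph{Step 1: replacing one row.} Let $\m$ and $\m'$ have at most $\log^2n$ inflated rows and differ only in row $i$, where they use laws $\eta,\eta'\in\{\xi,\xi',\xi^\circ\}$. Put $\delta=|m_4(\eta)-m_4(\eta')|$. We claim that for every $A$,
\begin{equation}\label{e:swap}
|\P_\m(E)-\P_{\m'}(E)|\le\frac{C\delta+o(1)}n\Big(\P_{\m^i}(E)+\frac1n\sum_{j\ne i}\P_{\m^{ij}}(E)\Big)+O(n^{-A}).
\end{equation}

Condition on the other rows, and assume parts (1) and (2) of Lemma~\ref{l:space} for $I=\{i\}$. Let $\mathbf x$ be row $i$ of $W$ without its diagonal entry, and set $y=\sqrt n\,V^T\mathbf x$ and $b=G_{ii}$. With $s(z)=\mathbf x^T(z-W_I)^{-1}\mathbf c_i$, the Schur complement formula gives
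\[
\det(z-W)=\det(z-W_I)\,\big(z-W_{ii}-s(z)\big).
\]
For $z=z_a$, the function $1/(z-\zeta)$ and its $z$-derivative lie in the complexification of $\cR$. Their coordinate vectors $\beta,\beta'$ satisfy
\[
B\beta=z\beta,\qquad B\beta'=z\beta'+\beta,\qquad\Theta\beta=-1,\qquad\Theta\beta'=0.
\]
In setting (A), $\psi$ depends on row $i$ only through $s(z)/(z-W_{ii})$ and its derivative. At $z_a$ these equal $n^{-1/2}y^T(B-W_{ii})^{-1}$ applied to $\beta$ and $\beta'$. In setting (O), $\psi$ depends on row $i$ only through $s(z)+W_{ii}$ and its derivative. These equal $n^{-1/2}(y^T-b\Theta)$ applied to $\beta$ and $\beta'$.

Consequently, for $|b|\le n^\kappa$, we have $E=\{T_by\in\cS\}$. Here $\cS$ is defined by $k$ strict quadratic inequalities depending only on the other rows, and
\[
T_b^{-1}y=y-bn^{-1/2}(B^{-1})^Ty\ \text{ in (A)},\qquad T_b^{-1}y=y+b\,\Theta^T\ \text{ in (O)}.
\]
Let $p_{\eta,b}$ be the image of $p_\eta$ under $T_b$. By Lemmas~\ref{l:space}(1) and \ref{l:edge},
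\[
|p_{\eta,b}-p_{\eta',b}|\le\Big(C\delta\sum_j|V_j|^4+o(1/n)\Big)\gamma_{3/2},\qquad|\partial_b^3p_{\eta,b}|\le Cn^{-3/2+3\kappa}\gamma_{3/2}.
\]
The event $|b|\le n^\kappa$ holds w.o.p., and the first two moments of $b$ are the same under both laws. By Taylor expansion in $b$, the two conditional probabilities of $E$ differ by at most
\[
\Big(C\delta\sum_j|V_j|^4+o(1/n)\Big)\gamma_{3/2}(\cS)+O(n^{-A}).
\]
If row $i$ is inflated, then $y$ has law $\gamma_2$, and $T_by$ has density at least $c\gamma_{7/4}$ for $|b|\le n^\kappa$. Thus
\begin{equation}\label{e:inflate}
\gamma_{3/2}(\cS)\le C\gamma_{7/4}(\cS)\le C\,\P_{\m^i}(E\mid\text{other rows}).
\end{equation}
This proves \eqref{e:swap} in setting (O), where $\delta=0$.

In setting (A), it remains to bound $\E_{\m^i}[\one_E\sum_j|V_j|^4]$. The inflated rows $j$ contribute $o(1/n)$ to the sum, since $V$ is spread. For the others, use Lemma~\ref{l:space}(3) and the fact that $\sum_jG_{ji}^4\le Cn$ w.o.p. It then suffices to show that
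\begin{equation}\label{e:second}
\E_{\m^i}\big[\one_E\,|\Pi\hat G_j|^4\big]\le C\,\P_{\m^{ij}}(E)+O(n^{-A}).
\end{equation}

Condition on the rows other than $j$, and on $G_{ji}$ and $G_{jj}$. We may assume that these two entries are at most $n^\kappa$ in size, and that Lemma~\ref{l:space}(1),(2) hold for $\{j\}$ and $\{i,j\}$. Let $y'$ be the coordinate vector of $\Pi\hat G_j$ in $\cV_{\{i,j\}}$. Since $\cV_{\{j\}}$ restricts into $\cV_{\{i,j\}}$, we have $E=\{y'\in\cS'\}$ for a set $\cS'$ defined by $k$ strict quadratic inequalities. Apply Lemma~\ref{l:edge} to $\cS'\cap\{|y'|^2>u\}$ and integrate over $u\le n^\kappa$. This bounds the conditional expectation in \eqref{e:second} by $C\gamma_{3/2}(\cS')+O(n^{-A})$.

Now $\gamma_{3/2}(\cS')$ is the conditional probability of $E$ when $\hat G_j$ has i.i.d.\ $N(0,3/2)$ entries. In that case the vector $T_by$ associated with row $j$ is Gaussian, with mean $o(1)$ and covariance $\frac32\mathrm{Id}+o(1)$. Its density is at most $C\gamma_{7/4}$. So \eqref{e:inflate}, applied to row $j$, gives \eqref{e:second}. This proves \eqref{e:swap}.

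\emph{Step 2: replacing all rows.} For measurable $F\colon\cA^k\to[0,1]$, let $J(\m)=\int F(\mathbf z)\P_\m(E)\,d\mathbf z$. Let $J_r$ be the maximum of $2^{-l(\m)}J(\m)$ over mixed laws with at most $r$ rows assigned $\xi$ or $\xi'$. The laws with $r=0$ belong to $\cC_K$.

If $l(\m)>\log^2n$, then $2^{-l(\m)}J(\m)=O(n^{-A})$. Otherwise, use \eqref{e:swap} to change one of these $r$ rows to $\xi^\circ$. We obtain $J_r\le(1+C/n)J_{r-1}+O(n^{-A})$. Since $A$ is arbitrary,
\begin{equation}\label{e:upper}
J_n\le CJ_0+O(n^{-A}).
\end{equation}
Changing the rows from $\xi$ to $\xi'$ one at a time now gives
\begin{equation}\label{e:diff}
|J(\xi)-J(\xi')|\le\big(C|m_4(\xi)-m_4(\xi')|+o(1)\big)J_0+O(n^{-A}).
\end{equation}

\emph{Step 3: a crude bound on the gaps.} Let $h=n^{-A_0}$ with $A_0\ge4$, and fix a compact subset of $\cA$. We claim that under $\xi$, for large $n$,
\begin{equation}\label{e:crude}
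\P(\text{some eigenvalue in this set has another within distance }h)\le n^{21}h^2.
\end{equation}
Let $\mathcal P$ be the set of $(z_1,z_2)\in\cA^2$ such that
\[
1.4h\le|z_1-z_2|\le2h,\qquad|\psi(z_1)|>1/h,\qquad|\psi(z_2)|>10/h.
\]
Work on the event that the second sum in $\psi$ and its derivative are $O(n)$. Every point with $|\psi|>1/h$ is within $2nh$ of an eigenvalue, so $|\mathcal P|\le Cn^3h^4$.

If the eigenvalues near $\cA$ are $n^2h$-separated, then $\psi(z)=(z-\lambda)^{-1}+O(1/(nh))$ within $3nh$ of each such eigenvalue $\lambda$. In that case $\mathcal P$ is empty. By Lemma~\ref{l:apriori}(1), $\E|\mathcal P|\le Cn^{17/2}h^6$ for the laws defining $J_0$. By \eqref{e:upper} with $k=2$, the same bound holds under $\xi$.

Suppose $\lambda$ is an eigenvalue as in \eqref{e:crude}. For $r=1.5h$ and for $r=h/20$, choose a circle around $\lambda$, with radius in $[r,1.01r]$, that stays at distance $ch/n$ from the spectrum. The mean of $(z-\lambda)\psi(z)$ on it is the number of eigenvalues inside. This is at least $2$ for the first circle and at least $1$ for the second. So the circles contain points with $|\psi|\ge1.3/h$ and $|\psi|\ge19/h$, respectively. Near the circles, $|\psi'|\le Cn^3/h^2$. Hence $|\mathcal P|\ge c(h/n^3)^4$, and Markov's inequality gives \eqref{e:crude}.

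\emph{Step 4: conclusion.} By \eqref{e:crude} and Lemma~\ref{l:apriori}(1), we may choose $h_0=n^{-A_0}$ so that the eigenvalues near the support of $F_n$ are $h_0$-separated with probability $1-O(n^{-3k-1})$. This holds under $\xi$, under $\xi'$, and under the laws defining $J_0$.

Take all $h_a$ equal to $h=h_0n^{-k-3}$, and let $F=F_n\prod_{a<b}\one\{|z_a-z_b|>3h\}$. On the separation event, the relevant part of $\{|\psi|>1/h\}$ lies between the unions of the disks $D(\lambda_i,(1\pm Cn^{-k-2})h)$. Therefore
\[
(\pi h^2)^{-k}\int F\,\one_E\,d\mathbf z=N(F_n)+o(1).
\]
The left side is at most $Cn^{3k}$ w.o.p.\ and is always polynomially bounded, while $N(F_n)\le n^k$. So $(\pi h^2)^{-k}J(\m)=\E_\m N(F_n)+o(1)$ for all these laws. The lemma now follows from \eqref{e:diff}. \qed

\section{Proofs of Auxiliary Lemmas}\label{s:aux}
\begin{proof}[Proof of Lemma~\ref{l:weight}]
The block in Section~\ref{s:schur} has squared norm $2(x^2+r^2+\sigma^2)$. Mixtures of log-convex functions are log-convex, so
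\[
\Phi(x,r,\sigma)=\bar p(x,r,\sigma)\,e^{K(x^2+r^2+\sigma^2)}
\]
is log-convex on $\R^3$. It is even in $r$ and in $\sigma$, hence nondecreasing in $|r|$ and $|\sigma|$. For $z=x+iy$, a change of variables gives
\[
w(q_z)=\int_0^\infty\bar p\big(x,r,\sqrt{r^2+y^2}\big)\frac{r\,dr}{\sqrt{r^2+y^2}}.
\]
Define $\hat w$ by replacing the denominator with $\sqrt{1+r^2+y^2}$. The function $\sqrt{r^2+y^2}$ is convex in $y$, so $\Phi(x,r,\sqrt{r^2+y^2})$ is log-convex in $(x,y)$. So is $e^{x^2+y^2}(1+r^2+y^2)^{-1/2}$. This proves the convexity claim.

Clearly $\hat w\le w\le(1+y^{-2})\hat w$. For $|y|\le1$, the monotonicity of $\Phi$ bounds the part of $w$ with $r\le1$ by a constant times the part of $\hat w$ with $1\le r\le2$. Hence $w\le C\hat w$.

Let $f(r)=\bar p(x,r,r)$, so that $w(x,0)=\int_0^\infty f$. By monotonicity, $f\le Cw(x,0)$ on $[0,2]$, and
\[
e^{-K|\Delta|}f(\min(r,\sigma))\le\bar p(x,r,\sigma)\le e^{K|\Delta|}f(\max(r,\sigma)).
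\]
Up to the factors $e^{\pm K|\Delta|}$, it follows that $w(x,\Delta)$ lies between $w(x,0)$ and
\[
\int_{r\ge0,\ r^2>\Delta}f(r)\frac{r\,dr}{\sqrt{r^2-\Delta}}.
\]
The weight multiplying $f$ here differs from $1$ by $O(|\Delta|^{1/2})$ in $L^1[0,2]$, and by $O(|\Delta|)$ uniformly on $[2,\infty)$. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:space}]
\emph{Step 1: norm bounds.} For $l,l'<d$, we have
\[
n^{-1}\operatorname{tr}(W^l)^TW^{l'}=\delta_{ll'}+o(1)\quad\text{w.o.p.}
\]
For the mean, this is the usual moment computation for independent entries; the inflated rows are a perturbation of rank $O(\log^2n)$. The fluctuation is $O(n^{-1/2})$ in every $L^p$, by Burkholder's inequality, because resampling a row is a rank-one change.

The same asymptotics then hold for all $W_I$ with $|I|\le n^\kappa$. Given $W_I$, the Hanson--Wright inequality puts each inner product of the vectors $W_I^l\mathbf c_a$ within $n^{-1/4}$ of its mean, with failure probability $e^{-c\sqrt n}$. So the following event $\Omega_0$ holds w.o.p.: $\|W\|\le C$, and for every $|I|\le n^\kappa$ the Gram matrix of $(W_I^l\mathbf c_a)_{a\in I,\,l<d}$ is at least $\frac12\mathrm{Id}$.

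If $g^a=r^a/Q$, then $Q(W_I)v_I(\mathbf g)=\sum_ar^a(W_I)\mathbf c_a$. Hence on $\Omega_0$, for all such $I$,
\begin{equation}\label{e:krylov}
\|\mathbf g\|\le C|v_I(\mathbf g)|,\qquad\|\Theta\|\le C,\qquad\|B\|\le C,
\end{equation}
where the last bound uses \eqref{e:VB}. In setting (A), $Q(B)=0$ and $|Q(0)|\ge\eps^d$ give $\|B^{-1}\|\le C$.

\emph{Step 2: restriction.} The coefficient sequences $(g_l)$ of elements of $\cR$ are exactly the real solutions of the linear recurrence with characteristic polynomial $Q$. Suppose vectors $y_l\in\R^{I^c}$ satisfy this recurrence and
\[
y_{l+1}=W_Iy_l-\sum_{a\in I}g^a_l\mathbf c_a.
\]
Then $y_l=v_I(S^l\mathbf g)$. Indeed, the difference of two such sequences has the form $W_I^le$ with $Q(W_I)e=0$, and $Q(W_I)$ is invertible.

Apply this after deleting coordinate $j$. The restriction of $y_0=v_I(\mathbf g)$ to $(I\cup\{j\})^c$ is then
\begin{equation}\label{e:restrict}
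v_{I\cup\{j\}}(\mathbf g,g^j),\qquad\text{where }g^j_l=-y_l(j).
\end{equation}
This proves the first claim in (3).

\emph{Step 3: delocalization in setting (A).} Let $\hat V$ be $V$ without row $j$. Row $j$ of \eqref{e:VB} reads
\[
V_j(B-W_{jj})=n^{-1/2}\Big(\hat G_j\hat V-\sum_{a\in I}G_{ja}\Theta_a\Big).
\]
The columns of $\hat V$ lie in $\cV_{I\cup\{j\}}$, and $\|(B-W_{jj})^{-1}\|\le C$ w.o.p. This proves the rest of (3). The space $\cV_{I\cup\{j\}}$ has bounded dimension and is independent of row $j$. So $\max_j|V_j|\le n^{-1/2+\kappa}$ w.o.p.

\emph{Step 4: delocalization in setting (O).} As in \cite{RV15}, we exploit the independence of one column from the rest of the matrix. In this step, constants do not depend on $\eps_0$ unless indicated. Set
\[
l_0=\Big\lceil\frac{\log n}{\log(1/(2\eps_0))}\Big\rceil,\qquad\nu_l=(4d+9)^l\lceil n^{\kappa/4}\rceil,
\]
with $\eps_0$ so small that $\nu_{l_0}\le n^\kappa$. Let $L_{l_0}=C(\eps_0)/n$ and $L_l=C(C^{l+1}\sqrt{\nu_{l+1}/n}+L_{l+1})$. We prove by downward induction on $l$ that for each $I$ with $|I|\le\nu_l$, the bound
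\begin{equation}\label{e:induct}
|g^a_l|\le L_l\,|v_I(\mathbf g)|\qquad\text{for all }\mathbf g\in\cR^I\text{ and }a\in I
\end{equation}
fails on $\Omega_0$ with probability at most $n^{2(l_0-l)}\exp(-n^{\kappa/5})$. For $l=l_0$ it follows from \eqref{e:krylov} and Cauchy's estimate $|g_l|\le C(\eps_0)(2\eps_0)^l\|g\|$.

Assume \eqref{e:induct} for $l+1$, and let $J\subset I^c$ have $4(d+2)\nu_l$ elements. For $g\in\cR$ and $\alpha\in\R^J$, put $y_m=(S^mg)(W_I)\alpha$, so that
\[
g_m\alpha=W_Iy_m-y_{m+1}.
\]
By Step 2, the restriction of $y_m$ to $(I\cup J)^c$ is $v_{I\cup J}(S^m\mathbf f)$, where $f^b_m=-y_m(b)$ for $b\in J$ and $f^a=0$ for $a\in I$. Thus $|y_l|\le C^{l+1}|y_0|$ by \eqref{e:krylov}, and $|y_{l+1}(b)|\le L_{l+1}|y_0|$ by induction.

Moreover, $y_l$ lies in $\cV_{I\cup J}\oplus\R^J$. This space has dimension at most $(d+1)\nu_{l+1}$ and is independent of the rows in $J$. By Hanson--Wright, these rows of $W_I$ have projections onto it of norm at most $C\sqrt{\nu_{l+1}/n}$, with failure probability $e^{-c\nu_l}$. We conclude that for all $g$, $\alpha$, and $b\in J$,
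\[
|g_l\alpha_b|\le L'\,|g(W_I)\alpha|,\qquad L'=C^{l+1}\sqrt{\nu_{l+1}/n}+L_{l+1}.
\]
So each column of $g(W_I)$ indexed by $J$ is at distance at least $|g_l|/L'$ from the span of the others. By the negative second moment identity, at least $3|J|/4$ singular values of this block are at least $|g_l|/(2L')$. Summing over disjoint blocks $J$ gives
\begin{equation}\label{e:robust}
\|\mathsf P\,g(W_I)\|_\HS^2\ge cn\,|g_l|^2/L'^2
\end{equation}
for all $g\in\cR$ and all orthogonal projections $\mathsf P$ of corank at most $(d+2)\nu_l$.

Next, $Q(W_I)$ has at most $\nu_l$ singular values below $n^{-d}$, with failure probability $e^{-c\nu_l}$. To see this, follow \cite{TV10} and delete $\lfloor\nu_l/d\rfloor$ rows from a linear factor $W_I-z$. By Hanson--Wright, each remaining row is at distance at least $n^{-1/2}$ from the span of the others. The remaining singular values are therefore at least $1/n$.

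Fix $a\in I$, and condition on $W_I$ and on the columns $\mathbf c_{a'}$ with $a'\ne a$. Let $\mathsf P_0$ be the orthogonal projection that removes the vectors $g(W_I)\mathbf c_{a'}$, for all $g\in\cR$ and $a'\neq a$, and the top $\nu_l$ left singular vectors of $Q(W_I)^{-1}$. Then $|v_I(\mathbf g)|\ge|\mathsf P_0g^a(W_I)\mathbf c_a|$.

For fixed $g$, cap the singular values of $\mathsf P_0g(W_I)$ at the $\nu_l$-th largest one. The resulting matrix has squared Hilbert--Schmidt norm at least $\nu_l$ times its squared operator norm, and at least $cn|g_l|^2/L'^2$ by \eqref{e:robust}. By Hanson--Wright,
\[
|\mathsf P_0g(W_I)\mathbf c_a|\ge c\,|g_l|/L'
\]
with failure probability $e^{-c\nu_l}$. Both sides are $n^C$-Lipschitz in $g$. A net of polynomial size extends the bound to all $g$, with additive error $\|g\|/n$, which \eqref{e:krylov} absorbs. This completes the induction.

Solving the recursion gives $L_0\le C(\eps_0)\,C^{l_0}n^{-1/2+\kappa/4}$. This is at most $n^{-1/2+\kappa}$ for small $\eps_0$ and large $n$. Now \eqref{e:induct} with $l=0$ bounds $\Theta$, which completes the proof of (1). Applied to \eqref{e:restrict}, it gives $\max_j|V_j|\le n^{-1/2+\kappa}$ w.o.p.

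\emph{Step 5: distance from the lattice.} Let $V$ be any $N\times d'$ matrix with orthonormal columns, and let $\varphi(\theta)=\E e^{i\langle V\theta,\boldsymbol\eta\rangle}$, where $\eta$ is one of our four laws. If $\bar\eta$ is the difference of two independent copies of $\eta$, then
\[
|\E e^{iu\eta}|\le\exp\big(-\tfrac12\E(1-\cos u\bar\eta)\big),\qquad\P(c\le|\bar\eta|\le C)\ge c.
\]
By the definition of $\ell(V)$, it follows that
\begin{equation}\label{e:char}
|\varphi(\theta)|\le\exp\big(-c\min(|\theta|^2,n^{2\kappa})\big)\qquad\text{for }|\theta|\le c\,\ell(V).
\end{equation}

For our basis $V$, delocalization gives $\ell(V)\ge\frac12n^{1/2-\kappa}$. It remains to exclude $L\le\ell(V)<2L$ for each of the $O(\log n)$ dyadic multiples $L$ of this number up to $n^A$. Put $\rho=n^\kappa/L$. After a rotation of the basis, $V$ lies in the set of orthonormal frames with $\ell\ge L$ whose first column is within $2\rho$ of $p/|p|$ for some nonzero $p\in\Z^N$ with $|p|\le3L$. Counting lattice points, this set contains a $C\rho$-net of size at most
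\[
C^n(1+L/\sqrt n)^N\rho^{-N(d'-1)}\le C^n\rho^{-Nd'}n^{-N/3}.
\]
The bounded pairs $(B,\Theta)$ have a $\rho$-net of polynomial size. By \eqref{e:VB}, some net points satisfy
\begin{equation}\label{e:net}
\big\|\sqrt n\,(W_IV'-V'B'-\mathbf C_I\Theta')\big\|_\HS\le C\sqrt n\,\rho.
\end{equation}
For fixed $V'$ and any vector $b$, Fourier inversion and \eqref{e:char} give
\[
\E\exp\big(-|V'^T\boldsymbol\eta-b|^2/\rho^2\big)\le C\rho^{d'}\int|\varphi(\theta)|e^{-\rho^2|\theta|^2/4}\,d\theta\le C\rho^{d'}.
\]
The rows of $W_I$ are independent of each other and of $\mathbf C_I$. By Markov's inequality, \eqref{e:net} has probability at most $C^n\rho^{Nd'}$. The union bound is $C^nn^{-N/3}$, which proves (2).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:edge}]
Let $V$ have $d'$ columns, and set $Y=V^T\boldsymbol\eta$, $\tau=n^{-4A-d'}$, and $A'=4A+d'+1$. Let $c_l$ be the cumulants of $\eta$. For $|\theta|\le n^\kappa$, expand
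\[
\log\varphi(\theta)=-\frac{|\theta|^2}2+\sum_{l\ge3}\frac{c_l}{l!}\sum_j(i\langle V_j,\theta\rangle)^l,\qquad\sum_j|V_j|^l\le d'\,n^{(l-2)(\kappa-1/2)}.
\]
Exponentiate, and truncate at a fixed order so high that the error integrates to $O(\tau)$. The result is the Fourier transform of a function $p_\eta=(1+R_\eta)\gamma_1$. The terms involving only $c_3$ are the same for all three laws. The term linear in $c_4$ is the stated quartic. All other terms have coefficients $O(n^{-3/2+3\kappa})$.

Let $Y'=Y+\tau Z$, with $Z$ an independent standard Gaussian vector. Use \eqref{e:char} for $n^\kappa\le|\theta|\le cn^{A'}$, and the Gaussian factor for larger $\theta$. Fourier inversion shows that $Y'$ has density $p_\eta+O(\tau)$ uniformly. Since $|Y|,|Z|\le n^\kappa$ w.o.p., this gives the claimed formula for $Y'$.

Finally, normalize the quadratics defining $\cS$ to have unit coefficient vectors. If exactly one of $Y,Y'$ lies in $\cS$, then w.o.p.\ one of these quadratics is at most $\tau^{1/2}$ in absolute value at $Y'$. We have $|p_\eta|\le C\gamma_{3/2}$. By the Carbery--Wright inequality, this event has probability $O(\tau^{1/4}+\tau n^{\kappa d'})=O(n^{-A})$.
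\end{proof}

\end{document}
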